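# The sharp dependence on the degree in projective Schwartz–Zippel and dimension growth bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Dehennin's conjecture that a variety of pure dimension $m$ and degree $d$ in $\mathbb P^n_{\mathbb Q}$ has $O_n(d^{n/(n+1)}B^{m+1})$ rational points of height at most $B$. For irreducible varieties of degree $d\ge5$ we prove the bound $O_n(d^{2-2/(m+2)}B^m)$, in every codimension and with no logarithmic factor. We show that this exponent of $d$ is optimal, which answers questions of Cluckers and Glazer.

## 1. Introduction

A *variety* is a reduced closed subscheme of $\mathbb P^n_{\mathbb Q}$, and *irreducible* means irreducible over $\mathbb Q$. We represent rational points by primitive integer vectors $x$ and write $|x|=\max|x_i|$. For $B\ge1$, let $X(B)$ be the set of rational points of $X$ with $|x|\le B$. Implied constants depend only on $n$ and on any indicated parameters.

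### Previous results

The classical Schwartz–Zippel bound for $X$ of pure dimension $m$ and degree $d$ is $\#X(B)\ll dB^{m+1}$. Dehennin [De] conjectured that $d$ can be replaced by $d^{n/(n+1)}$, and showed that this would be optimal. He proved the conjecture for unions of linear spaces, for $n=2$, and, up to a power of $\log B$, for $n=3$.

For irreducible $X$ of degree $d\ge4$, Salberger [Sa2], building on Heath-Brown [HB], proved the uniform dimension growth bound $\#X(B)\ll_{d,\varepsilon}B^{m+\varepsilon}$. The following was known about the dependence on $d$.

* Castryck, Cluckers, Dittmann and Nguyen [CCDN] proved $\#X(B)\ll d^{O(1)}B^m$ for $d\ge5$.
* Binyamini, Cluckers and Kato [BCK] proved $\#X(B)\ll d^2B^m(\log 2B)^{O(1)}$ for hypersurfaces. Dehennin extended this to all codimensions.
* Keeping the logarithmic factor, the exponent $2$ was lowered to $4/3$ for curves [CG, De]. Dehennin also obtained $\frac{6(n-1)}{3n-1}$ for surfaces, $\frac{36n-52}{15n-5}$ for threefolds with $n\le6$, and $\frac{209}{105}$ for fourfolds in $\mathbb P^5$. Assuming his conjecture, he obtained $2-\frac2{n+1}$ in general.
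* Cluckers and Glazer [CG] showed that the exponent for hypersurfaces is at least $2-\frac2n$. They asked for the optimal exponent, both for hypersurfaces and in general codimension. The survey [Cl, §5.1] mentions a conjectural bound $O(dB)$ for plane curves.

### New results

**Theorem A.** *Let $X\subset\mathbb P^n$ have pure dimension $m<n$ and degree $d$. Then, for all $B\ge1$,*
$$\#X(B)\ll d^{\frac n{n+1}}B^{m+1}.$$

**Theorem B.** *Let $X\subset\mathbb P^n$ be irreducible of dimension $m\ge1$ and degree $d\ge5$. Then, for all $B\ge1$,*
$$\#X(B)\ll d^{\,2-\frac2{m+2}}B^m.$$

Theorem B is stronger than Dehennin's conditional bound: it has no logarithm, and its exponent is smaller in codimension at least two. The exponent drops further when $X$ lies on no hypersurface of small degree. For $1\le m<n$ put
$$r=n-m,\qquad \alpha=\frac n{n+1}\Big(1+\frac1r\Big)=1+\frac m{r(n+1)}.$$
Then $\alpha=2-\frac2{m+2}$ if $r=1$, and $\alpha<2-\frac2{m+2}$ if $r\ge2$.

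**Theorem C.** *For each $\varepsilon>0$ there is an integer $D=D(n,\varepsilon)$ with the following property. Let $X\subset\mathbb P^n$ be irreducible of dimension $1\le m<n$ and degree $d$, and not contained in a hypersurface of degree at most $D$. Then $\#X(B)\ll_\varepsilon d^{\alpha+\varepsilon}B^m$. For $r=1$ this also holds with $\varepsilon=0$.*

**Theorem D.** *Let $1\le m<n$ and $e\ge2$. There is a geometrically integral complete intersection $X\subset\mathbb P^n_{\mathbb Q}$ of $r$ hypersurfaces of degree $e$ such that, with $d=e^r$,*
$$\#X(B)\gg\min(B^{n+1},\,d^\alpha B^m).$$
*This holds for all $B\ge1$ if $m\ge2$, and for $1\le B\le e^{n/(n+1)}$ if $m=1$.*

The two terms agree at $B=e^{n/(n+1)}$, and $X$ lies on no hypersurface of degree less than $e$. So $\alpha$ cannot be lowered in Theorem C. Taking hypersurfaces in a coordinate subspace $\mathbb P^{m+1}\subset\mathbb P^n$ shows that the exponent of $d$ in Theorem B is optimal for all $m$ and $n$. In particular, no uniform bound $O(dB)$ holds for irreducible plane curves.

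Together with the trivial bound $O(B^{n+1})$, Theorems B and D give the exact order of the worst case for hypersurfaces.

**Corollary.** *For $n\ge3$, $d\ge5$ and $B\ge1$, the maximum of $\#X(B)$ over irreducible hypersurfaces $X\subset\mathbb P^n$ of degree $d$ is*
$$\asymp\min\big(B^{n+1},\ d^{\,2-\frac2{n+1}}B^{n-1}\big).$$

We work only over $\mathbb Q$. The hypothesis $d\ge5$ is needed only to quote [CCDN] for bounded $d$.

### Method

For Theorem A we sort points by the successive minima of their orthogonal lattices, and reduce each group modulo a prime adapted to it. Reduction modulo a large prime was used for covering problems with linear subspaces in [BHPT, ST].

Section 4 uses the $p$-adic determinant method [HB, Sa1, Sa2]. Our division into light and heavy residue classes is modelled on the division by multiplicity in [BCK]. The treatment of heavy classes is in the spirit of the work on ill-distributed sets in [HV, W]. We measure the height relative to a critical scale, which is $d^{n/(n+1)}$ for hypersurfaces. The determinant method then loses only a small power of this ratio, and a tail estimate accompanying Theorem A absorbs the loss.

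## 2. Preliminaries

### Lattices

Let $\Lambda\subset\mathbb R^{n+1}$ be a lattice with successive minima $\lambda_1\le\dots\le\lambda_k$ for the norm $|\cdot|$. Put $N_\Lambda(t)=\#\{v\in\Lambda:|v|\le t\}$. By standard geometry of numbers [Ca], $\Lambda$ has a basis with $|b_i|\asymp\lambda_i$, and
$$\prod_i\lambda_i\asymp\det\Lambda,\qquad N_\Lambda(t)\asymp\prod_i\max(1,t/\lambda_i).\tag{1}$$
If $k=n+1$, Mahler's relations $\lambda_i(\Lambda)\lambda_{n+2-i}(\Lambda^*)\asymp1$ for the dual lattice give
$$N_\Lambda(t)\asymp\frac{t^{n+1}}{\det\Lambda}\,N_{\Lambda^*}(1/t).\tag{2}$$
A primitive sublattice of $\mathbb Z^{n+1}$ and its orthogonal lattice have the same determinant.

A *$k$-plane* is a $k$-dimensional linear subspace $L\subset\mathbb P^n$ defined over $\mathbb Q$. Its height $H(L)$ is the determinant of its lattice of integer vectors. By Schmidt [Sch], there are $O(H^{n+1})$ planes of height at most $H$. The minima of an integer lattice are at least $1$, so (1) gives
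$$\#L(B)\ll B^{k+1}/H(L)\qquad\text{if }H(L)\ll B.\tag{3}$$

For $x\in\mathbb P^n(\mathbb Q)$, let $\mu_1(x)\le\dots\le\mu_n(x)$ be the minima of $x^\perp=\{a\in\mathbb Z^{n+1}:a\cdot x=0\}$. Fix independent vectors $a_i(x)\in x^\perp$ with $|a_i(x)|=\mu_i(x)$. Let $L_j(x)$ be the plane of codimension $j$ cut out by $a_1(x),\dots,a_j(x)$. It contains $x$. The saturation of the lattice spanned by these $j$ vectors lies in $x^\perp$, so its minima are $\mu_1(x),\dots,\mu_j(x)$. Hence
$$H(L_j(x))\asymp\mu_1(x)\cdots\mu_j(x)\ll|x|.\tag{4}$$

### Quoted results

Let $h_X$ be the Hilbert function of $X$. Besides the theorems of Bézout and Bertini and the estimates of Chebyshev and Mertens, we use three results.

**(Q1)** [Ch] If $X$ has pure dimension $m$ and degree $d$, then $h_X(t)\le d\binom{t+m}m$.

**(Q2)** [CCDN, Theorem 1] If $X$ is irreducible of dimension $m$ and degree $d\ge5$, then $\#X(B)\ll d^{O(1)}B^m$.

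**(Q3)** [CCDN, main theorem of §3] Let $f$ be an irreducible integer form of degree $e$ in $v+2$ variables, where $1\le v<n$. Then some form not divisible by $f$, of degree $\ll e^4B^{2e^{-1/v}}+e\log B$, vanishes at all rational points of $\{f=0\}$ of height at most $B$.

The bound in [CCDN] contains a further factor $b(f)\|f\|^{-1/(ve^{1+1/v})}$. This is $O(1)$ by their estimate $b(f)\ll\max(1,e^{-2}\log\|f\|)$.

### Reduction modulo $p$

Let $I\subset\mathbb Z[x_0,\dots,x_n]$ be the ideal generated by all integer forms vanishing on $X$. Let $X_p\subset\mathbb P^n_{\mathbb F_p}$ be the scheme defined by its reduction $\bar I$. Since $\mathbb Z[x]/I$ is torsion-free, $\mathbb F_p[x]/\bar I$ has Hilbert function $h_X$. For $\xi\in\mathbb P^n(\mathbb F_p)$ and $k\ge1$ put
$$\ell_{X,\xi}(k)=\dim_{\mathbb F_p}\mathcal O_{X_p,\xi}/\mathfrak m_\xi^k,$$
which is $0$ if $\xi\notin X_p$. This is nondecreasing in $k$, and $\ell_{\mathbb P^n,\xi}(k)=\binom{k+n-1}n\le k^n$.

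**Lemma 1.** *If $t\ge(n+1)kp$, then $\sum_\xi\ell_{X,\xi}(k)\le h_X(t)$.*

*Proof.* Given $\xi$, choose coordinates $y_i$ over $\mathbb F_p$ with $\xi=(1:0:\dots:0)$. The form $E_\xi=y_0\prod_{i=1}^n(y_0^{p-1}-y_i^{p-1})$ has degree at most $np$. It is nonzero at $\xi$ and vanishes at every other $\mathbb F_p$-point.

Consider the forms $E_\xi^kG$ of degree $t$. Since $\deg G\ge k$, their dehomogenizations fill $\mathcal O_{X_p,\xi}/\mathfrak m_\xi^k$. They vanish to order at least $k$ at all other $\mathbb F_p$-points. So $(\mathbb F_p[x]/\bar I)_t$ maps onto $\bigoplus_\xi\mathcal O_{X_p,\xi}/\mathfrak m_\xi^k$. ∎

Taking $k=1$ and using (Q1), we get $\#X_p(\mathbb F_p)\ll dp^m$ for $X$ of pure dimension $m$ and degree at most $d$.

## 3. Proof of Theorem A

We prove the theorem together with a tail estimate.

**Proposition 2.** *Let $X$ have pure dimension $m<n$ and degree at most $d$, where $d\ge1$ is real. Put $r=n-m$ and $T_0=d^{1/(r(n+1))}$. Then $\#X(B)\ll d^{n/(n+1)}B^{m+1}$. Moreover, for $K\ge1$,*
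$$\#\{x\in X(B):\mu_r(x)>KT_0\}\ll K^{-\frac1{2n+3}}\,d^{\frac n{n+1}}B^{m+1}.\tag{5}$$

*Proof.* The *type* of $x$ is the tuple $\mathbf t=(t_1,\dots,t_r)$ of powers of two with $t_i\le\mu_i(x)<2t_i$. Let $N_{\mathbf t}$ be the number of points of $X(B)$ of type $\mathbf t$. Put
$$T=t_r,\qquad\tau=t_1\cdots t_r,\qquad\sigma=t_r/t_1.$$

*First bound.* Choose a prime $p$ with $(n+1)BT<p\le2(n+1)BT$. Let $x\in X(B)$ have type $\mathbf t$. Every point with the same reduction as $x$ lies in $\Lambda=\mathbb Zx+p\mathbb Z^{n+1}$. This lattice has determinant $p^n$, and
$$p\Lambda^*=\{a\in\mathbb Z^{n+1}:a\cdot x\equiv0\bmod p\}.$$
If $|a|\le T$ then $|a\cdot x|<p$. Therefore $N_{p\Lambda^*}(T)=N_{x^\perp}(T)$, which is $\ll T^r/\tau$ by (1). Since $p/B\asymp T$, (1) and (2) give
$$N_\Lambda(B)\ll\frac{B^{n+1}}{p^n}\cdot\frac{T^r}\tau\ll\frac B{\tau T^m}.$$
There are $\ll dp^m\ll dB^mT^m$ possible reductions. Hence
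$$N_{\mathbf t}\ll dB^{m+1}/\tau.\tag{6}$$

*Second bound.* For $x$ of type $\mathbf t$, write $a_i=a_i(x)$. The plane $L_r(x)$ is cut out by each of the $\sigma$ tuples
$$(a_1,\dots,a_{r-1},a_r+ja_1),\qquad0\le j<\sigma.$$
In each tuple the $i$-th vector has norm at most $4t_i$. There are $O(\tau^{n+1})$ integer tuples with this property, so only $O(\tau^{n+1}/\sigma)$ planes $L_r(x)$ arise. By (3) and (4),
$$N_{\mathbf t}\ll\tau^nB^{m+1}/\sigma.\tag{7}$$

*Summation.* Put $u=\tau/T_0^r$ and $w=\max(u,1/u,\sigma)$. By (6) and (7),
$$\frac{N_{\mathbf t}}{d^{n/(n+1)}B^{m+1}}\ll\min\Big(\frac1u,\frac{u^n}\sigma\Big)\le w^{-\frac1{n+1}}.$$
The last inequality is clear if $w=u$ or $w=1/u$. If $w=\sigma$, take the geometric mean of the two terms with weights $\frac n{n+1}$ and $\frac1{n+1}$.

Let $\kappa(\mathbf t)=\max_i|\log_2(t_i/T_0)|$. Each ratio $t_i/T_0=(t_i/\tau^{1/r})u^{1/r}$ lies in $[w^{-2},w^2]$. Thus
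$$N_{\mathbf t}\ll2^{-\kappa(\mathbf t)/(2n+2)}\,d^{\frac n{n+1}}B^{m+1}.$$
There are $O((j+1)^r)$ types with $\kappa(\mathbf t)\le j$, so summing over all types proves the first claim. The points counted in (5) have $\kappa(\mathbf t)>\log_2K-1$, and summing over those types proves (5). ∎

## 4. Auxiliary forms

For irreducible $X$ of positive dimension, let $\omega_X(B)$ be the least degree of a form over $\mathbb Q$ that vanishes on $X(B)$ but not on $X$.

**Proposition 3.** *For $0<\varepsilon\le1$ there is $D=D(n,\varepsilon)$ with the following property. Let $X$ be irreducible of dimension $1\le m<n$ and degree $d$, and not contained in a hypersurface of degree at most $D$.*

*(a) If $r=1$, then $\omega_X(\rho\,d^{n/(n+1)})\ll_\varepsilon d\rho^\varepsilon$ for all $\rho\ge1$.*

*(b) For any $r$, we have $\omega_X(B)\ll_\varepsilon d^{1/r+\varepsilon}B^\varepsilon$ for all $B\ge1$.*

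We need three lemmas. The first is a form of [Sa1, Lemma 2.4]. Write $y_+=\max(y,0)$.

**Lemma 4.** *Let $x^{(1)},\dots,x^{(s)}$ be rational points of a variety $V\subseteq\mathbb P^n$ whose reductions lie in $\Omega\subset\mathbb P^n(\mathbb F_p)$. Let $F_1,\dots,F_s$ be integer forms of the same degree, and put $\Delta=\det(F_i(x^{(j)}))$. Then*
$$v_p(\Delta)\ge\sum_{k\ge1}\Big(s-\sum_{\xi\in\Omega}\ell_{V,\xi}(k)\Big)_+.$$

*Proof.* Group the columns by residue class. By Laplace expansion and the subadditivity of $y\mapsto y_+$, it suffices to treat $\Omega=\{\xi\}$. After a unimodular change of coordinates and scaling by $p$-adic units, we have $x^{(j)}=(1,z^{(j)})$ with $z^{(j)}\in p\mathbb Z_{(p)}^n$.

Let $\mathcal R\subset\mathbb Z_{(p)}^s$ be the image of $\mathbb Z_{(p)}[Z_1,\dots,Z_n]$ under evaluation at these points. The polynomial $\prod_j(Z_i-z_i^{(j)})$ evaluates to zero, so each $Z_i$ is nilpotent in $\mathcal R/p\mathcal R$. Hence $\mathcal R/p\mathcal R$ is a quotient of $\mathcal O_{V_p,\xi}/\mathfrak m_\xi^N$ for some $N$.

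Choose a set $\mathcal B$ of monomials whose members of degree $k$ form a basis of $\mathfrak m_\xi^k/\mathfrak m_\xi^{k+1}$, for each $k\ge0$. By Nakayama's lemma their images span $\mathcal R$. So $\Delta$ is a $\mathbb Z_{(p)}$-combination of determinants whose rows come from $s$ distinct members of $\mathcal B$. A monomial of degree $k$ gives a row divisible by $p^k$. Among any $s$ members of $\mathcal B$, at least $(s-\ell_{V,\xi}(k))_+$ have degree at least $k$. Summing over $k\ge1$ proves the lemma. ∎

**Lemma 5.** *There is $c_1=c_1(n)$ with the following property. Let $\Delta\ne0$ be the determinant of $s$ monomials of degree $M\ge1$ at $s$ points of $\mathbb P^n(B)$. Let $R\ge2$, and assume either*

*(i) $B\le R$, or*

*(ii) $s=\binom{M+n}n$ and $B\le RM^{n/(n+1)}$.*

*Then, for every $P\ge1$,*
$$\sum_{P<p\le2P}v_p(\Delta)\log p\le c_1sM\log R.$$

*Proof.* We have $|\Delta|\le s^sB^{sM}$ and $s\le(n+1)^M$. So
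$$\log|\Delta|\le sM(\log B+O(1)),\tag{8}$$
which settles case (i).

In case (ii), apply Lemma 4 with $V=\mathbb P^n$ and $\Omega=\mathbb P^n(\mathbb F_p)$. We have $\#\Omega\le(p+1)^n$, $\ell_{\mathbb P^n,\xi}(k)\le(k+n)^n/n!$ and $s\ge M^n/n!$. Comparison with an integral gives, for every prime $p$,
$$v_p(\Delta)\ge s\sum_{k\ge1}\Big(1-\frac{(k+n)^n(p+1)^n}{M^n}\Big)_+\ge s\Big(\frac n{n+1}\cdot\frac M{p+1}-n-1\Big).$$
Recall that $\sum_{p\le y}\frac{\log p}{p+1}=\log y+O(1)$ and $\sum_{p\le y}\log p\ll y$. The primes $p\le M$ outside $(P,2P]$ therefore contribute at least
$$sM\Big(\frac n{n+1}\log M-O(1)\Big)$$
to $\log|\Delta|$. Subtracting this from (8) proves the lemma. ∎

**Lemma 6.** *Let $0<\theta<1$, and let $X$ be irreducible with $1\le\dim X<n$. Let $e$ be the least degree of a hypersurface containing $X$. If $e>(2/\theta)^n$, then $\omega_X(B)\ll_\theta(eB^\theta)^{5^n}$.*

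*Proof.* Let $V\supseteq X$ be irreducible of dimension $v<n$. Choose $v+2$ coordinates, of which $v+1$ are algebraically independent on the affine cone over $V$. The polynomials in these coordinates that vanish on this cone form a homogeneous prime ideal $(f)$ of height one. We have $e\le\deg f\le\deg V$, since linear projection does not increase degree.

By (Q3) we obtain a form $g\notin(f)$ in these coordinates, of degree $\ll_\theta(\deg V)^4B^\theta$. Multiplying by a coordinate if necessary, we may assume $\deg g>0$. Then $g$ vanishes on $V(B)$ but not on $V$.

If $g$ does not vanish on $X$, we stop. Otherwise we replace $V$ by a component $V'\supseteq X$ of $V\cap\{g=0\}$. By Bézout's theorem,
$$B^\theta\deg V'\ll_\theta(B^\theta\deg V)^5.$$
Start with a hypersurface of degree $e$ containing $X$, which is irreducible by minimality. The process stops at the latest when $V=X$, hence after fewer than $n$ replacements. ∎

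*Proof of Proposition 3.* Put $\theta=\varepsilon/(3\cdot5^n)$ and $D=\lceil(2/\theta)^n\rceil$. Constants may depend on $\theta$. In case (a) put $B=\rho d^{n/(n+1)}$ and $R=2\rho$. In case (b) put $R=2B$. Let $P=\lceil CR^\theta\rceil$, where $C=C(n,\theta)\ge1$ is fixed in Step 3.

Let $e>D$ be the least degree of a hypersurface containing $X$. In case (a), $e=d$. If $e\le P$, then $B\le RP\ll R^2$ in both cases, and Lemma 6 gives $\omega_X(B)\ll R^\varepsilon$. So we assume $e>P$. The implied constants in Steps 1–3 do not depend on $C$.

*Step 1: choice of degrees.* Put $b=\lfloor2c_1/\theta\rfloor+1$ and $Q=2(n+1)bP$. We choose positive integers $M,M'$ with
$$h_X(QM)\ll P^{n-\theta}h_X(M),\qquad P\le M'<e.\tag{9}$$

In case (a), take $M=M'=d-1$. Then $h_X(M)=\binom{M+n}n\gg d^n$, while $h_X(QM)\ll P^{n-1}d^n$ by (Q1). This gives (9). Also $B\le RM^{n/(n+1)}$, so Lemma 5(ii) applies to the determinants below.

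In case (b), take $M'=P$ and $M=Q^j$, where $j\ge0$ is least with
$$h_X(Q^{j+1})\le Q^{n-\theta}h_X(Q^j).$$
Such a $j$ exists by (Q1), because $m<n-\theta$. By minimality, $M^{n-\theta}\le h_X(M)\ll dM^m$. Hence
$$M\ll d^{1/(r-\theta)}\le d^{1/r+\varepsilon}.$$
In this case Lemma 5(i) applies to the determinants below.

*Step 2: light classes.* Put $s=h_X(M)$, and choose monomials $F_1,\dots,F_s$ of degree $M$ that are linearly independent on $X$. For a prime $p\in(P,2P]$, call $\xi\in\mathbb P^n(\mathbb F_p)$ *light* if $\ell_{X,\xi}(bM)\le s/2$, and *heavy* otherwise.

Let $\Delta$ be the determinant of the $F_i$ at $s$ points of $X(B)$ in one light class. Lemma 4 gives
$$v_p(\Delta)\log p\ge\tfrac12\,bMs\,\theta\log R>c_1sM\log R.$$
So $\Delta=0$ by Lemma 5. Hence a nontrivial linear combination of the $F_i$ vanishes at all points of $X(B)$ in this class.

Multiply these forms over all $p\in(P,2P]$ and all light classes. The product has degree $\ll P^{n+1}M$. It does not vanish on $X$, since $X$ is irreducible.

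*Step 3: heavy classes.* Let $S$ be the set of points of $X(B)$ whose reduction is heavy for every $p\in(P,2P]$. By Lemma 1 and (9), the number of heavy classes for each such $p$ is at most
$$2h_X(QM)/s\ll P^{n-\theta}.$$

Put $s'=\binom{M'+n}n$. Let $\Delta'$ be the determinant of all monomials of degree $M'$ at $s'$ points of $S$. Apply Lemma 4 with $V=\mathbb P^n$ and with $\Omega$ the set of heavy classes. For some $c_2=c_2(n,\theta)>0$, every term with $k\le c_2M'P^{\theta/n-1}$ is at least $s'/2$. Since $M'\ge P$, this upper limit for $k$ is at least $1$ when $C$ is large. Then $v_p(\Delta')\gg s'M'P^{\theta/n-1}$, and so
$$\sum_{P<p\le2P}v_p(\Delta')\log p\gg s'M'P^{\theta/n}.$$
We have $\log R\le\theta^{-1}\log P$ and $P\ge C$. So Lemma 5 forces $\Delta'=0$ once $C$ is large enough. Thus a nonzero form of degree $M'$ vanishes on $S$. It does not vanish on $X$, because $M'<e$.

Multiplying the forms from Steps 2 and 3 gives
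$$\omega_X(B)\ll P^{n+1}M+M'\ll R^\varepsilon M.$$
This proves both (a) and (b). ∎

## 5. Proof of Theorems B and C

Put $\eta=1/(2(n+1)^2)$. The next proposition removes the loss $\rho^\varepsilon$.

**Proposition 7.** *Let $X$ be irreducible of dimension $1\le m<n$ and degree $d$. Let $A\ge1$, $\delta\ge d^{1/r}$ and $B_0=\delta^{n/(n+1)}$. Suppose that*
$$\omega_X(\rho B_0)\le A\delta\rho^\eta\qquad\text{for all }\rho\ge1.\tag{10}$$
*Then $\#X(B)\ll_A(d\delta)^{n/(n+1)}B^m$ for all $B\ge1$.*

*Proof.* Constants may depend on $A$. Put $H_0=(d\delta)^{1/(n+1)}$, so that the goal is $\#X(B)\ll H_0^nB^m$. Since $d\delta\le\delta^{r+1}$, we have
$$\delta^{m-1}H_0\le B_0^m.\tag{11}$$

*Step 1: linear spaces on $X$.* We claim that, for $K\ge1$, the number of $(m-1)$-planes $L\subset X$ with $H(L)\le KH_0$ is $O(d\delta K^\eta)$.

Let $C\ge A^2$ be a large constant, and choose a prime $p$ with $CK\delta<p\le2CK\delta$. By (10), there is a form $g$ that vanishes on $X(CKB_0)$ but not on $X$, with
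$$\deg g\le A\delta(CK)^\eta<p.$$

Let $L$ be one of the planes in question, and let $\Lambda$ be its lattice, of rank $m$. Take $v\in\Lambda\setminus p\Lambda$. The lattice $\mathbb Zv+p\Lambda$ has determinant $p^{m-1}H(L)$. By (1) and (11), it contains a vector $y\ne0$ with
$$|y|\le c(n)\,(2C)^{1-1/m}KB_0\le CKB_0<p,$$
provided $C$ is large enough. Hence $g(y)=0$, and in particular $\deg g>0$. Also $y\notin p\Lambda$, so $y$ is a nonzero multiple of $v$ modulo $p\Lambda$.

Suppose $g|_L\ne0$. Write $g|_L$ in a basis of $\Lambda$ and scale it to a primitive integer form. We have just shown that its reduction vanishes on all of $\Lambda/p\Lambda=\mathbb F_p^m$. This is impossible for a nonzero polynomial of degree less than $p$.

So $L$ is a component of $X\cap\{g=0\}$, and Bézout's theorem proves the claim. Now sum dyadically, using Schmidt's bound for heights up to $H_0$ and the claim for larger heights. This gives
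$$\sum_{\substack{L\subset X\\ \dim L=m-1}}\frac1{H(L)}\ll H_0^n+\sum_{j\ge0}\frac{d\delta\,2^{j\eta}}{2^jH_0}\ll H_0^n.\tag{12}$$

*Step 2: counting points.* Put $\rho=\max(1,B/B_0)$. By (10), $X(B)$ lies in a variety $Y\subset X$ of pure dimension $m-1$ and degree at most $d_1=Ad\delta\rho^\eta$. If $B\le B_0$, Theorem A for $Y$ finishes the proof. So assume $B=\rho B_0$, and put
$$T=\rho^{(2n+3)\eta}\,d_1^{\frac1{(r+1)(n+1)}}\ll\delta^{\frac1{n+1}}\rho^{(2n+4)\eta}.$$
Every $x\in X(B)$ is of at least one of three kinds.

*Points with $\mu_{r+1}(x)>T$.* The variety $Y$ has codimension $r+1$. By (5), the number of these points is
$$\ll\rho^{-\eta}d_1^{n/(n+1)}B^m\ll H_0^nB^m.$$

*Points with $L_{r+1}(x)\subset X$.* By (3), (4) and (12), there are $\ll H_0^nB^m$ of these.

*Points with $\mu_{r+1}(x)\le T$ and $L_{r+1}(x)\not\subset X$.* These occur only if $m\ge2$, since $L_n(x)=\{x\}$. Let $W$ be a component of $Y$ through $x$. Then $W$ and $L_{r+1}(x)$ are distinct irreducible varieties of the same dimension. So one of the linear forms $a_1(x),\dots,a_{r+1}(x)$ does not vanish on $W$.

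Therefore $x$ lies in the union $Y'$ of all proper intersections of a component of $Y$ with a hyperplane $a\cdot y=0$, where $a\in\mathbb Z^{n+1}$ and $0<|a|\le T$. The variety $Y'$ has pure dimension $m-2$ and degree $\ll d_1T^{n+1}$. Theorem A gives
$$\#Y'(B)\ll d_1^{\frac n{n+1}}T^nB^{m-1}\ll H_0^n\,\rho^{(2n^2+4n+1)\eta}B_0B^{m-1}\le H_0^nB^m,$$
because $(2n^2+4n+1)\eta\le1$. ∎

*Proof of Theorem C.* If $r=1$, Proposition 3(a) with exponent $\eta$ gives (10) for $\delta=d$. Proposition 7 then gives $\#X(B)\ll d^{2n/(n+1)}B^m$.

If $r\ge2$, put $\varepsilon'=\min(\eta,\varepsilon/2)$ and $\delta=d^{1/r+2\varepsilon'}$. Then $B_0\le\delta\le d$. Proposition 3(b) gives
$$\omega_X(\rho B_0)\ll_\varepsilon d^{1/r+\varepsilon'}(\rho d)^{\varepsilon'}\le\delta\rho^\eta.$$
So Proposition 7 applies, and $(d\delta)^{n/(n+1)}\le d^{\alpha+\varepsilon}$. ∎

*Proof of Theorem B.* Fix $m$ and use induction on $n\ge m+1$. Take $D$ from Theorem C with $\varepsilon=2-\frac2{m+2}-\alpha$. This $\varepsilon$ is zero if $r=1$ and positive otherwise. By (Q2) we may assume $d\ge5D$.

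If $X$ lies on no hypersurface of degree at most $D$, Theorem C gives the result. This covers the case $n=m+1$.

Otherwise $n\ge m+2$, and a nonzero form $f$ of degree at most $D$ vanishes on $X$. Choose $q\in\{0,\dots,D\}^{n+1}$ with $f(q)\ne0$, say with $q_0\ne0$. The projection from $q$,
$$\pi(x)=(q_0x_i-q_ix_0)_{1\le i\le n},$$
is a finite morphism on $X$. Its geometric fibres have at most $D$ points, since a line through $q$ meets $\{f=0\}$ in at most $D$ points. Thus $X'=\pi(X)\subset\mathbb P^{n-1}$ is irreducible of dimension $m$, and $5\le d/D\le\deg X'\le d$. Moreover
$$\#X(B)\le D\cdot\#X'(2DB).$$
The induction hypothesis finishes the proof. ∎

## 6. Proof of Theorem D

**Lemma 8.** *There is $C=C(n)\ge1$ such that, for all reals $1\le t_1\le\dots\le t_n$, there are $\gg\prod_it_i^{2(n+1-i)}$ points $x\in\mathbb P^n(\mathbb Q)$ with $|x|\le Ct_1\cdots t_n$ and $\mu_i(x)\le Ct_i$ for all $i$.*

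*Proof.* Lengths $\|\cdot\|$ are Euclidean. First let $\Gamma\subset\mathbb R^{n+1}$ be a lattice of rank $k\ge2$ generated by vectors of length at most $1$, and let $t\ge1$. Take a basis with $|b_i|\asymp\lambda_i\le1$. The vectors $\sum z_ib_i$ with $1\le z_i\le t/\lambda_i$ and $\gcd(z_1,z_2)=1$ are primitive and have length $O(t)$. Since $\sum_pp^{-2}<\frac12$, there are $\gg t^k/\det\Gamma$ of them.

On the other hand, $N_\Gamma(t)\ll t^k/\det\Gamma$. Applying the lower bound at a large constant multiple of $t$, we find $\gg t^k/\det\Gamma$ primitive vectors with length in $(t,C_1t]$, for some $C_1=C_1(n)$.

Now we build flags $0=\Gamma_0\subset\dots\subset\Gamma_n$ of primitive sublattices of $\mathbb Z^{n+1}$. Given $\Gamma_{i-1}$, project $\mathbb Z^{n+1}$ onto its orthogonal complement. The image has rank $n+2-i\ge2$ and determinant $1/\det\Gamma_{i-1}$, and it is generated by vectors of length at most $1$. Choose a primitive vector $w_i$ in it with $t_i<\|w_i\|\le C_1t_i$. Let $\Gamma_i$ be the preimage of $\mathbb Zw_i$.

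Then $\det\Gamma_i=\|w_1\|\cdots\|w_i\|\asymp t_1\cdots t_i$. So the number of flags is
$$\gg\prod_{i=1}^nt_i^{\,n+2-i}\,t_1\cdots t_{i-1}=\prod_{i=1}^nt_i^{2(n+1-i)}.$$
Each $w_i$ lifts to a vector of $\Gamma_i$ of length at most $\|w_1\|+\dots+\|w_i\|\ll t_i$. Hence $\Gamma_n=x^\perp$ for a point $x$ with the required properties.

Finally, given $\Gamma_n$ and $\Gamma_{i-1}$, the vector $w_i$ lies in the projection of $\Gamma_n$. Every nonzero vector of that projection has length at least $\min_{j\ge i}\|w_j\|>t_i$. So there are $O(1)$ possibilities for $w_i$, and each $x$ arises from $O(1)$ flags. ∎

*Proof of Theorem D.* Put $T=e^{1/(n+1)}/(3C)$, with $C$ as in Lemma 8.

*Step 1: a union of planes.* If $T\ge1$, let $\mathcal A$ be the set of hyperplanes $a\cdot y=0$ with $a\in\mathbb Z^{n+1}$ and $0<|a|\le CT$. Then $\#\mathcal A<e$. Let $Z$ be the union of all $(m-1)$-planes that are intersections of members of $\mathcal A$. If $T<1$, let $Z$ be a coordinate $(m-1)$-plane.

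In both cases $Z$ is cut out, as a set, by rational forms of degree $e-1$. This is clear if $T<1$. If $T\ge1$ and $y\notin Z$ is a geometric point, then each plane of $Z$ lies in a member of $\mathcal A$ that misses $y$. The product of all members missing $y$ thus vanishes on $Z$ and not at $y$. Multiplying by a power of a coordinate that is nonzero at $y$ brings its degree to $e-1$.

*Step 2: the variety.* Multiplying these forms by the coordinates shows that the forms of degree $e$ vanishing on $Z$ define an immersion of $\mathbb P^n\setminus Z$. Apply Bertini's theorems [J, §6] $r$ times, each time to a variety of dimension at least $2$. We obtain $r$ such forms that cut out a smooth, geometrically irreducible variety of dimension $m$ in $\mathbb P^n\setminus Z$. They can be chosen over $\mathbb Q$, since $\mathbb Q$ is infinite.

Let $X\supset Z$ be the scheme they define in $\mathbb P^n$. Every component of $X$ has dimension at least $m>\dim Z$, so none lies in $Z$. Thus $X$ is a geometrically irreducible, generically reduced complete intersection. It is therefore geometrically integral of degree $d=e^r$.

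*Step 3: counting.* Note that $d^\alpha\asymp T^{n(r+1)}$. If $T<1$ or $B<C$, a coordinate $(m-1)$-plane in $Z$ already supplies enough points. Indeed, it has $\gg B^m$ points if $m\ge2$, and $B$ is bounded in these cases if $m=1$.

Otherwise put $B'=B/C\ge1$. Every rational point with $\mu_{r+1}(x)\le CT$ lies on $Z$. Lemma 8 with all $t_i=\min(T,B'^{1/n})$ gives
$$\#Z(B)\gg\min(T^n,B')^{n+1}.$$
This is $\gg B^{n+1}$ when $B\le e^{n/(n+1)}$.

It remains to treat $m\ge2$ and $B>e^{n/(n+1)}$. Here $B'\ge T^n$. Take $t_i=T$ for $i\le r+1$. For the other $m-1$ indices take
$$t_i=U=(B'/T^{r+1})^{1/(m-1)}\ge T.$$
Then $t_1\cdots t_n=B'$, and Lemma 8 gives
$$\#Z(B)\gg T^{(r+1)(n+m)}U^{m(m-1)}=T^{n(r+1)}B'^m\gg d^\alpha B^m.$$
Since $Z\subset X$, the theorem follows. ∎
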